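\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
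\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\begin{abstract}
Displays with $G$-structure exist for every cocharacter. We show that the dimension swept out by a family which also carries a crystal is bounded by the contribution of the adjoint slopes that are at most one. This is a characteristic $p$ counterpart of the bounds that Griffiths transversality imposes on period maps. In particular, every Newton stratum of an $F$-isocrystal of rank $r$ on a smooth variety has codimension at most $\lfloor r^2/4\rfloor$. We deduce that a smooth proper variety over a finite field with a large local system of rank $r$, whose adjoint trace field has degree $e$, has dimension at most $e\lfloor r^2/4\rfloor$. We also show that an averaged form of Deligne's minuscule axiom is necessary for the existence of a Shimura variety in characteristic $p$.
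\end{abstract}

\title{$G$-crystals, Newton strata, and large local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime and let $G$ be a reductive group. A $p$-divisible group with $G$-structure can be described by linear algebra in two ways, through a display or through a crystal. When $(G,\mu)$ is of Hodge type, Daniels \cite{Dan} attaches a $G$-crystal to each nilpotent $(G,\mu)$-display, and uses it to identify the Rapoport--Zink functors that come from the two descriptions. The cocharacter $\mu$ is minuscule throughout that work.

Both descriptions make sense without this restriction. There are $(G,\mu)$-displays for every $\mu$ \cite{Lau}, and over perfect rings their moduli are modelled on a Schubert cell of dimension $\langle 2\rho,\mu\rangle$. Crystals of non-minuscule type come from the cohomology of smooth proper families and, through the theory of companions, from $\ell$-adic local systems. This paper asks how much of the moduli of displays can be swept out by a family that carries a crystal.

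Over $\mathbb{C}$ the corresponding question is answered by Griffiths transversality. The tangent spaces to the image of a period map consist of commuting nilpotent endomorphisms. Hence a variation of Hodge structure of rank $r$ depends on at most $\lfloor r^2/4\rfloor$ parameters, whatever its weight; see \cite{CKT} for finer results. This argument is not available in characteristic $p$, where the differential of a period map can vanish identically. Nevertheless we obtain the same bound.

Let $X$ be a smooth, proper, geometrically connected variety over a finite field of characteristic $p$, and let $\ell\neq p$. Let $\cL$ be a lisse $\overline{\qq}_\ell$-sheaf on $X$ which is a direct sum of irreducible sheaves with determinants of finite order. Every semisimple sheaf has this form after constant twists of its summands. The Frobenius polynomials of $\End(\cL)$ have coefficients in a number field \cite{Del12}. We call the field they generate the \emph{adjoint trace field}. Following \cite{Kol}, we say that $\cL$ is \emph{large} if its pullback along every non-constant map from a smooth proper curve has infinite geometric monodromy.

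\begin{introthm}\label{thm-A}
Suppose that $\cL$ has rank $r$ and that its adjoint trace field has degree $e$ over $\qq$. Then every irreducible closed subvariety $Y\subset X_{\overline{\ff}_p}$ contains an irreducible closed subvariety $Z$ with
\[
\dim Y-\dim Z\le e\lfloor r^2/4\rfloor
\]
such that $\cL$ has finite geometric monodromy on every smooth proper curve mapping to $Z$. In particular, if $\cL$ is large, then $\dim X\le e\lfloor r^2/4\rfloor$.
\end{introthm}

For $r=2,3$ and every $e$, both bounds are attained. For all $r$ and $e$, the first bound is optimal up to a factor of two; see \S\ref{sub-examples}. We do not assume that $X$ lifts to characteristic zero, or that $\cL$ comes from geometry.

Theorem \ref{thm-A} follows from a local statement. Let $\cE$ be a convergent $F$-isocrystal of rank $r$ on an irreducible variety $Y$ over $\overline{\ff}_p$. In Definition \ref{def-h} we attach an integer $h(\cE)$ to its generic fiber. It satisfies $h(\cE)\le\lfloor r^2/4\rfloor$. If $\cE$ comes from a $G$-isocrystal with generic Newton point $\nu$, then
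\begin{equation}\label{eq-hG}
h(\cE)\le h_G(\nu):=\sum_{0<\langle\alpha,\nu\rangle\le 1}\langle\alpha,\nu\rangle ,
\end{equation}
where $\alpha$ runs over the absolute roots of $G$. If $G=\mathrm{GL}_r$ and $\nu$ has slopes $i\in\zz$ with multiplicities $h^i$, then $h_G(\nu)=\sum h^ih^{i+1}$. This is the rank of the horizontal distribution on the complex flag variety.

A \emph{lattice} in $\cE$ is a locally free integral structure over the Witt vectors of the perfection of $Y$. A display gives such a lattice, but we allow the Hodge type to jump. At a point $z$, the graded lattice for the slope filtration is a point of an affine Grassmannian, and $\delta(z)$ denotes the dimension of the closure of this point. The lattice is \emph{geometrically constant} at $z$ if its geometric fiber at $z$ descends to $\overline{\ff}_p$, as happens on a central leaf. See \S\ref{section-prelim} for these definitions.

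\begin{introthm}\label{thm-B}
Let $z_0,\dots,z_m$ be points of $Y$ with distinct Newton polygons, such that $z_0$ is the generic point and each $z_{i+1}$ is a specialization of $z_i$.
\begin{enumerate}[$(i)$]
\item We have $m\le h(\cE)$.
\item If $\cE$ has a lattice which is geometrically constant at $z_0$, then $m+\delta(z_m)\le h(\cE)$.
\end{enumerate}
If $Y$ is smooth, every irreducible component of every Newton stratum has codimension at most $h(\cE)$.
\end{introthm}

For example, in a smooth proper family over a smooth base, the Newton strata of $H^i$ have codimension at most $\lfloor b_i^2/4\rfloor$, where $b_i$ is the Betti number.

The previous general bound known to us comes from the purity theorem of de Jong and Oort \cite{dJO}. It is the length of the longest chain of polygons above the generic one. Drinfeld and Kedlaya \cite{DK} proved that consecutive generic slopes of an indecomposable $F$-isocrystal differ by at most one, and together these results give a bound of order $r^3/12$. Theorem \ref{thm-B} shows that such long chains of polygons are not realized by any family of crystals.

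As an application we obtain a necessary condition for the existence of a Shimura variety in characteristic $p$.

\begin{introcor}\label{cor-C}
Let $G$ be a reductive group scheme over $\zz_p$. Let $Y$ be an irreducible variety over $\overline{\ff}_p$ with a convergent $G$-isocrystal, and fix a lattice in its value on a faithful representation. Let $\nu$ be the generic Newton point, and assume:
\begin{enumerate}[$(a)$]
\item the lattice is geometrically constant at the generic point, and $\dim Y=\langle2\rho,\nu\rangle$;
\item the basic locus has an irreducible component $Z$ whose generic point $z$ satisfies $\delta(z)=\dim Z$.
\end{enumerate}
Then $\langle\alpha,\nu\rangle\le1$ for every root $\alpha$.
\end{introcor}

Suppose that $\nu$ is the Galois average $\bar\mu$ of a dominant cocharacter $\mu$. Then $(a)$ holds if $Y$ has dimension $\langle2\rho,\mu\rangle$ and is generically $\mu$-ordinary. Condition $(b)$ holds if the basic locus is non-empty and uniformized by an affine Deligne--Lusztig variety. So a variety with these properties can carry a $G$-crystal only if $\langle\alpha,\bar\mu\rangle\le 1$ for all $\alpha$. The condition involves only the average $\bar\mu$. This is in keeping with B\"ultel's moduli spaces without complex points \cite{Bul}.

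Our substitute for the rank of a period map is the rate of growth of certain inseparable degrees. Let $K$ be the function field of $Y$, and let $M$ be a lattice in $\cE$ over $W(K^{\perf})$. We say that $M$ is \emph{defined over} a finite purely inseparable extension $K'$ of $K$ if it comes from a crystal over $K'$. If $M$ is defined over $K$, then $F^{-n}M$ is defined over $K^{1/p^n}$, which has degree $p^{n\dim Y}$. The main technical result of the paper replaces $\dim Y$ by $h(\cE)$.

\begin{introthm}\label{thm-D}
Suppose that $M$ is geometrically constant. There is a constant $C$ such that, for every $n\ge0$, the lattice $F^{-n}M$ is defined over a purely inseparable extension of $K$ of degree at most $Cp^{nh(\cE)}$.
\end{introthm}

Theorem \ref{thm-B} is deduced as follows. Along a divisor where the Newton polygon jumps, a Hasse invariant of $F^{-n}M$ vanishes to an order proportional to $p^{-n}$. The extension in Theorem \ref{thm-D} must therefore have ramification index at least a constant times $p^n$. So the exponent of growth drops by one when we pass to the residue field. Since the exponent cannot become negative, there are at most $h(\cE)$ jumps.

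Several ingredients have precedents. The splitting of slope filtrations over inseparable extensions is familiar from work of Katz \cite{Kat} and of Oort and Zink \cite{OZ}. For $p$-divisible groups, $h_G(\nu)$ is the dimension of a central leaf \cite{Oor04}. In that case the unipotent group of Definition \ref{def-h} is the one that D'Addezio and van Hoften \cite{DvH} relate to the formal geometry of leaves. Lemma \ref{lem-large} is an integral, non-abelian form of the vanishing of extensions across large slope gaps in \cite{DK}. The passage from constant Newton polygons to finite monodromy follows Koshikawa \cite{Kos} and Tsuzuki \cite{Tsu}, and goes back to Oort \cite{Oor74} for abelian varieties.

Our results stop short of a complete analog of the theory of period maps. We do not prove that a subvariety $Z$ as in Theorem \ref{thm-A} passes through a general point of $Y$. Accordingly, we do not obtain the dimension bound for local systems that are only generically large.

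The paper is organized as follows. Section \ref{section-prelim} fixes our conventions on crystals and lattices and introduces $h(\cE)$. Theorem \ref{thm-D} is proved in \S\ref{section-descent}, and Theorem \ref{thm-B} in \S\ref{section-special}. In \S\ref{section-app} we prove Theorem \ref{thm-A} and Corollary \ref{cor-C} and discuss sharpness.

\subsection{Notation}
\begin{itemize}[leftmargin=*]
\item We put $k=\overline{\ff}_p$. A \emph{function field} is a finitely generated extension of $k$.
\item The perfection of a ring or scheme $R$ is $R^{\perf}$. The Frobenius of the Witt vectors $W(R)$ is $\sigma$.
\item The separable and algebraic closures of a field $K$ are $K^{\sep}\subset\overline K$.
\item A $G$-isocrystal is an exact tensor functor from representations of $G_{\qq_p}$ to $F$-isocrystals. Newton points are taken to be dominant, and $2\rho$ is the sum of the positive roots.
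\end{itemize}

\section{Preliminaries}\label{section-prelim}

\subsection{Frames, crystals, and lattices}\label{sub-frames}
We use the description of crystals by modules with connection; see \cite{BM} and \cite{Ked1}.

Let $R$ be a local ring of a smooth $k$-variety, for instance a function field. A \emph{frame} for $R$ is a $p$-adically complete flat $W(k)$-algebra $\cO$ with $\cO/p=R$, together with lifts $t_1,\dots,t_d$ of a $p$-basis. It has a Frobenius lift $\varphi$ with $\varphi(t_i)=t_i^p$, and
\begin{equation}\label{eq-pbasis}
\cO=\bigoplus_{I\in\{0,\dots,p-1\}^d}t^I\varphi(\cO).
\end{equation}
The module $\Omega$ of continuous differentials is free on the $dt_i$. There is a unique Frobenius-equivariant homomorphism $\cO\to W(R)$ compatible with the projections to $R$. We use it to regard $\cO$ as a subring of $W(R^{\perf})$. Then $\cO\cap pW(R^{\perf})=p\cO$.

An \emph{$F$-isocrystal} over $R$ is a finite projective $\cO[1/p]$-module $\cE$ with an integrable, topologically quasi-nilpotent connection $\nabla$ and a horizontal $\varphi$-linear map $F$ whose linearization is bijective. A \emph{crystalline lattice} is a free $\cO$-lattice in $\cE$ which is stable under $\nabla$. We impose no condition on $F$. If $f_1,f_2:\cO\to\cO'$ are congruent modulo $p$, there is a Taylor isomorphism
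\begin{equation}\label{eq-taylor}
f_1^*\cE\xrightarrow{\ \sim\ }f_2^*\cE,\qquad x\otimes1\mapsto\sum_{J\in\zz_{\ge0}^d}\nabla(\partial/\partial t)^J(x)\otimes\frac{(f_1(t)-f_2(t))^J}{J!},
\end{equation}
and it respects crystalline lattices. Thus $F$-isocrystals and crystalline lattices have pullbacks that do not depend on the frames or on the lifts of ring homomorphisms. We write $\cE^{\perf}$ for the pullback of $\cE$ to $W(R^{\perf})[1/p]$. The map $F$ is bijective on it.

Let $\cE$ be a convergent $F$-isocrystal on a $k$-variety $Y$. It gives an $F$-isocrystal over each local ring of a smooth variety mapping to $Y$. It also gives a module $\cE^{\perf}$ over $W(\cO_{Y^{\perf}})[1/p]$. A \emph{lattice} in $\cE$ is a finite locally free $W(\cO_{Y^{\perf}})$-submodule $M$ with $M[1/p]=\cE^{\perf}$. We use the same term over a local ring.

\begin{Def}\label{def-exponent}
Let $\cE$ be an $F$-isocrystal over a function field $K$, and let $M$ be a lattice in $\cE$. We say that $M$ is \emph{defined over} a finite extension $K'\subset K^{\perf}$ of $K$ if it is the pullback of a crystalline lattice in $\cE_{K'}$.

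For $h\in\zz$, we say that $M$ \emph{has exponent at most $h$} if there is a constant $C$ such that, for each $n\ge0$, the lattice $F^{-n}M$ is defined over such an extension $K_n$ with $[K_n:K]\le Cp^{hn}$.
\end{Def}

Since degrees are at least one, a lattice can have exponent at most $h$ only if $h\ge0$.

\begin{lemma}\label{lem-extend}
Suppose that $R$ is a discrete valuation ring with fraction field $K$. Let $\cE$ be an $F$-isocrystal over $R$, and let $N$ be a crystalline lattice in $\cE_K$. Then $N\cap\cE$ is a crystalline lattice in $\cE$, and its pullback to $W(R^{\perf})$ is $(N\otimes W(K^{\perf}))\cap\cE^{\perf}$.
\end{lemma}
\begin{proof}
The ring $\cO$ is regular local of dimension two, and the completion of $\cO_{(p)}$ is a frame for $K$. The module $N\cap\cE$ is finitely generated and reflexive, hence free. It is stable under $\nabla$, and it spans both $N$ and $\cE$. The last assertion follows from the equality $W(R^{\perf})=W(K^{\perf})\cap W(R^{\perf})[1/p]$.
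\end{proof}

\subsection{The slope filtration}\label{sub-slope}
Let $\cE$ be the generic fiber of a convergent $F$-isocrystal on a variety with function field $K$. Choose a frame $\cO$ for $K$. Then $\cE$ has a slope filtration by sub-$F$-isocrystals, in which the first step has the smallest slope \cite{Kat}, \cite[\S4]{Ked1}. Put $D=\gr\cE$. Over $K^{\perf}$ the filtration has a unique $F$-equivariant splitting
\[
s_\infty:D^{\perf}\xrightarrow{\ \sim\ }\cE^{\perf}.
\]

Let $\cO^{\sep}$ be the completed maximal unramified extension of $\cO$. Since $D$ is a sum of isoclinic objects, we have
\[
D\otimes_{\cO}\cO^{\sep}=D_k\otimes_{W(k)}\cO^{\sep},
\]
where $D_k$ is the $W(k)$-span of the solutions of the equations $F^mx=p^ax$ for $m\ge1$ and $a\in\zz$. These solutions are horizontal, and no new ones appear over $W(\overline K)$. The Galois group of $K$ acts continuously on the $F$-isocrystal $D_k$.

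A Galois-stable $W(k)$-lattice $N_k\subset D_k$ descends to a crystalline lattice $N\subset D$. We call such lattices \emph{constant}. Write $V=F^{-1}$. For $j\in\zz$, let $V^jN$ be the constant lattice attached to $V^jN_k$. Then $F$ induces horizontal isomorphisms
\begin{equation}\label{eq-Fiso}
\varphi^*(V^{j+1}N)\xrightarrow{\ \sim\ }V^jN.
\end{equation}
These definitions apply to any direct sum of isoclinic $F$-isocrystals in place of $D$.

\begin{Def}
A lattice $M$ in $\cE$ is \emph{geometrically constant} if $M\otimes W(\overline K)$ is spanned by a lattice in $s_\infty(D_k)$. Equivalently, $M=s_\infty(N\otimes W(K^{\perf}))$ for a constant lattice $N\subset D$.

For any lattice $M$, the graded lattice $\gr M\otimes W(\overline K)$ is a $\overline K$-point of the Witt vector affine Grassmannian of $D_k$ \cite{Zhu}, \cite{BS}. We let $\delta(M)$ be the dimension of the closure of this point.
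\end{Def}

Geometrically constant lattices exist, because the Galois group is compact. If $M$ is a lattice over a variety $Y$ and $z\in Y$, we put $\delta(z)=\delta(M_z)$.

Let $\langle\cE\rangle$ be the Tannakian category of $F$-isocrystals over $K$ generated by $\cE$. It has two fiber functors over $\cO[1/p]$, namely the forgetful functor and $\gr$. A \emph{splitting} is an isomorphism of tensor functors from $\gr$ to the forgetful functor which splits the slope filtration. Splittings exist fpqc locally \cite{Zie}. They form a torsor under the group $U$ of those tensor automorphisms $u$ of $\gr$ for which $u-1$ strictly lowers slopes. As $U$ is unipotent, splittings exist over $\cO[1/p]$.

The Lie algebra $\fu\subset\End(D)$ of $U$ is stable under $F$ and $\nabla$, because these operators are functorial and compatible with tensor products. Hence
\[
\fu=\bigoplus_{\lambda>0}\fu_\lambda,\qquad[\fu_\lambda,\fu_{\lambda'}]\subset\fu_{\lambda+\lambda'},
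\]
where $\fu_\lambda$ is an isoclinic $F$-isocrystal of slope $-\lambda$.

\begin{Def}\label{def-h}
We put $h(\cE)=\sum_{0<\lambda\le1}\lambda\dim\fu_\lambda$.
\end{Def}

Each term of this sum is an integer. Suppose that $\cE$ is the value of a $G$-isocrystal on a faithful representation. Then $\fu$ embeds in a form of $\mathrm{Lie}(G)$, graded by the Newton point. This proves (\ref{eq-hG}). The inequality $h(\cE)\le\lfloor r^2/4\rfloor$ follows from the case $G=\mathrm{GL}_r$ and the next lemma.

\begin{lemma}\label{lem-schur}
For real numbers $x_1,\dots,x_r$, the sum of those differences $x_i-x_j$ which lie in $(0,1]$ is at most $\lfloor r^2/4\rfloor$.
\end{lemma}
\begin{proof}
For $t\in[0,1)$, color each index $i$ by the parity of $\lfloor x_i-t\rfloor$. At most $\lfloor r^2/4\rfloor$ unordered pairs receive different colors. If $x_i-x_j\in(0,1]$, then $i$ and $j$ receive different colors for a set of $t$ of measure $x_i-x_j$. Now integrate over $t$.
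\end{proof}

\subsection{Purity}
The Newton polygon of a convergent $F$-isocrystal on a variety takes finitely many values and rises under specialization, and its level sets are locally closed \cite{Kat}, \cite[\S3]{Ked1}. We use purity in the form proved by Vasiu \cite[Main Theorem B]{Vas}: the Newton strata of an $F$-crystal over a reduced $\ff_p$-scheme are affine over that scheme.

\begin{lemma}\label{lem-purity}
Let $\cE$ be a convergent $F$-isocrystal on an irreducible $k$-variety $Y$. Assume either that $\cE$ has a lattice, or that $\cE$ extends to a smooth variety $X$ containing $Y$. Let $z$ be the generic point of an irreducible component of a Newton stratum of $Y$, of codimension $m$. Then there is a chain $z_0,\dots,z_m=z$ as in Theorem \ref{thm-B}.
\end{lemma}
\begin{proof}
In the second case, let $\cO$ be a frame for $\cO_{X,z}$. It is a regular local ring, so finite projective $\cO[1/p]$-modules are stably free. Adding a trivial $F$-isocrystal to $\cE$ does not change the Newton strata. So in both cases we may assume that there is a lattice over $\cO_{Y,z}^{\perf}$. After multiplying $F$ by a power of $p$, it is an $F$-crystal.

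Suppose that $z_i\ne z$ is a generization of $z$, and let $S$ be its closure in $\Spec\cO_{Y,z}$. The open Newton stratum of $S$ does not contain $z$. It is affine, since affineness can be tested after perfection. Its complement is therefore non-empty and of pure codimension one. Let $z_{i+1}$ be a generic point of this complement. Starting from the generic point $z_0$ of $Y$, we reach $z$ in exactly $m$ steps.
\end{proof}

\section{Lattices over inseparable extensions}\label{section-descent}

In this section we prove Theorem \ref{thm-D}. We keep the notation of \S\ref{sub-slope} and put $h=h(\cE)$. In \S\ref{sub-level} we measure how far a splitting is from being compatible with $F$ and $\nabla$. In \S\ref{sub-small} we improve a splitting in slopes at most one, at the cost of a field extension of degree at most $p^h$. In \S\ref{sub-big} we show that larger slopes require no field extension.

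When we extend $K$, we keep the category $\langle\cE\rangle$ and pull back its fiber functors and the group $U$.

\subsection{The level of a splitting}\label{sub-level}
A splitting $s$ determines elements $a\in\fu$ and $\omega\in\fu\otimes\Omega$ by
\[
s^{-1}\circ F\circ s=e^a\circ F,\qquad s^{-1}\circ\nabla\circ s=\nabla+\omega .
\]
From now on, $F$ and $\nabla$ denote the operators induced by those of $D$. Let $\theta=F\otimes\varphi^*$ act on $\fu\otimes\Omega$. The integrability of the connection of $\cE$ and the horizontality of its Frobenius give
\begin{equation}\label{eq-structure}
\nabla\omega+\tfrac12[\omega,\omega]=0,\qquad \omega+\nabla(e^a)e^{-a}=\Ad(e^a)(\theta\omega).
\end{equation}
If $s$ is replaced by $se^x$ with $x\in\fu$, the new pair $(a',\omega')$ is given by
\begin{equation}\label{eq-gauge}
e^{a'}=e^{-x}e^ae^{Fx},\qquad\omega'=\Ad(e^{-x})\omega+e^{-x}\nabla(e^x).
\end{equation}
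Since $\fu$ is nilpotent, these formulas can be expanded into Lie polynomials with rational coefficients. Their linear parts are
\[
\nabla\omega=0,\qquad\omega+\nabla a=\theta\omega,\qquad a'=a-x+Fx,\qquad\omega'=\omega+\nabla x .
\]

On $\fu_\lambda$ the operator $V$ has slope $\lambda$, and $pF$ has slope $1-\lambda$. An isoclinic operator of non-negative slope has bounded iterates. So there are constant lattices $\fn_\lambda\subset\fu_\lambda$ with
\begin{equation}\label{eq-lattices}
p\fn_\lambda\subset V\fn_\lambda\subset\fn_\lambda\quad(\lambda\le1),\qquad V\fn_\lambda\subset p\fn_\lambda\quad(\lambda>1).
\end{equation}
Put $\fn=\bigoplus\fn_\lambda$ and $\fn^j=V^j\fn$ for $j\in\zz$. These lattices decrease with $j$. They exhaust $\fu$ as $j\to-\infty$ and tend to zero as $j\to\infty$. Fix $c\ge1$ with $p^c\fn^{-1}\subset\fn$.

Let $N\subset D$ be the constant lattice corresponding to the lattice $M$ of Theorem \ref{thm-D}. Multiplying $\fn$ by a large power of $p$ affects neither (\ref{eq-lattices}) nor $c$. So we may assume the following.
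\begin{enumerate}[(N1)]
\item We have $\fn^j\cdot V^jN\subset p^2V^jN$.
\item Every term of degree at least two in the Campbell--Hausdorff series, in $\Ad(e^x)$, and in the differential of the exponential and its inverse, takes arguments in $p^{-c}\fn^j$ to $p^c\fn^j$.
\end{enumerate}
It suffices to arrange this for $j=0$, because $V$ respects the bracket and the action on $D$. Only finitely many terms occur in (N2), and we require the condition for their multilinear expressions, so that it persists after extension of scalars. In particular, $\exp(\fn^j)$ is a group which preserves $V^jN$.

\begin{Def}
A splitting has \emph{level $j$} if $a\in\fn^j$ and $\omega\in\fn^j\otimes\Omega$. It has \emph{level $j$ in slopes at most one} if this holds modulo the ideal $\fu_{>1}=\bigoplus_{\lambda>1}\fu_\lambda$.
\end{Def}

\subsection{Slopes at most one}\label{sub-small}
Throughout this subsection we work modulo $\fu_{>1}$, and we write $\fn^j$ for its image in $\fu/\fu_{>1}$. Thus
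\[
p\fn^j\subset\fn^{j+1}\subset\fn^j,\qquad\dim_K\fn^j/\fn^{j+1}=h .
\]
Since $\varphi^*\Omega\subset p\Omega$, the operator $\theta$ preserves each $\fn^j\otimes\Omega$. For a splitting of level $j$, equations (\ref{eq-structure}) and condition (N2) therefore give
\begin{equation}\label{eq-modp}
\nabla\omega\equiv0,\qquad\omega+\nabla a\equiv\theta\omega\pmod{p\fn^j}.
\end{equation}

\begin{lemma}\label{lem-pullback}
Let $K'/K$ be a finite purely inseparable extension with frame $(\cO',\varphi')$, and let $f:\cO\to\cO'$ lift the inclusion. If $s$ has level $j$ in slopes at most one, then so does $f^*s$.
\end{lemma}
\begin{proof}
The connection form of $f^*s$ is $f^*\omega$. The Frobenius of $f^*\cE$ is the composite of $f^*F$ with the Taylor isomorphism $(\varphi'f)^*\cE\to(f\varphi)^*\cE$. Transported by $s$, this Taylor isomorphism is the one for $D$ followed by $e^y$, for some $y\in(f\varphi)^*\fu$. Hence the element $a'$ attached to $f^*s$ satisfies $e^{a'}=e^{f^*a}e^{Fy}$, where $F$ is linearized. As $pF\fn^j\subset\fn^j$, it is enough to prove that $y\in p\,(f\varphi)^*\fn^j$.

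Introduce variables $\tau_1,\dots,\tau_d$. The element $y$ is the value of a power series $y(\tau)$ without constant term at $\tau_i=\varphi'f(t_i)-f\varphi(t_i)\in p\cO'$, the coefficients being pulled back by $f\varphi$. Up to sign, the logarithmic derivatives of $e^{y(\tau)}$ are the Taylor expansions of the elements $\omega(\partial/\partial t_i)$. Since $\fn^j$ is stable under $\nabla$, these expansions are series in the $\tau^J/J!$ with coefficients in $\fn^j$.

Each derivative $\partial y/\partial\tau_i$ is a Lie polynomial in $y(\tau)$ and these expansions, given by the inverse of the differential of the exponential. By (N2) and induction on $|J|$, we obtain
\[
y(\tau)=\sum_{J\ne0}y_J\,\tau^J/J!\qquad\text{with }y_J\in\fn^j .
\]
The coefficients tend to zero, because $y(\tau)$ is a polynomial in the series (\ref{eq-taylor}) for $\cE$ and the inverse of the one for $D$. Finally, $p^{|J|}/J!$ is divisible by $p$ for $J\ne0$.
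\end{proof}

\begin{lemma}\label{lem-small}
Suppose that there is a splitting over $K$ of level $j$ in slopes at most one. Then there is a splitting of level $j+1$ in slopes at most one over a purely inseparable extension $K'/K$ of degree at most $p^h$.
\end{lemma}
\begin{proof}
Let $s$ be the given splitting. Reducing $\omega$ gives a $K$-linear map
\[
\bar\omega:\Der(K)\to\fn^j/\fn^{j+1},
\]
whose kernel has codimension at most $h$. We claim that this kernel is closed under brackets and $p$-th powers.

We may check the claim over $K^{\sep}$. Choose a $k$-basis $e_1,e_2,\dots$ of $\fn^j_k/p\fn^j_k$ such that the $e_i$ with $i>h$ span the image of $\fn_k^{j+1}$. These vectors are horizontal. Write $\omega\equiv\sum e_i\otimes\omega_i$ modulo $p\fn^j$. Then $\ker\bar\omega$ is the common kernel of $\omega_1,\dots,\omega_h$. By (\ref{eq-modp}) the forms $\omega_i$ are closed, so $\ker\bar\omega$ is closed under brackets.

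Next write $pF(e_i)=\sum_lA_{li}e_l$ with $A_{li}\in k$. We have $A_{li}=0$ for $i>h$, because $pF(\fn_k^{j+1})=p\fn_k^j$. The Cartier operator $\mathsf C$ kills exact forms and is a left inverse of $p^{-1}\varphi^*$ modulo $p$. Applying it to the second congruence in (\ref{eq-modp}) gives
\[
\mathsf C\omega_l=\sum_{i\le h}A_{li}^{1/p}\,\omega_i .
\]
For a closed form $\eta$ and a derivation $\xi$, Cartier's formula reads
\[
\eta(\xi^p)=\xi^{p-1}(\eta(\xi))+(\mathsf C\eta)(\xi)^p .
\]
It follows that $\ker\bar\omega$ is closed under $p$-th powers, which proves the claim.

By Jacobson's correspondence, $\ker\bar\omega$ consists of the derivations that vanish on a subfield $K^p(y_1,\dots,y_{h'})$ of $K$ with $h'\le h$. So $\bar\omega$ is a linear combination of the $dy_i$. Put
\[
K'=K(y_1^{1/p},\dots,y_{h'}^{1/p}),
\]
and pull $s$ back to $K'$. We again write $(a,\omega)$ for the resulting pair. By Lemma \ref{lem-pullback} we still have $a\in\fn^j$. Since the $dy_i$ vanish over $K'$, we now have $\omega\in\fn^{j+1}\otimes\Omega$.

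By (\ref{eq-modp}), it follows that $\nabla a\in\fn^{j+1}\otimes\Omega$. So the class of $a$ is a horizontal element of
\[
\fn^j/\fn^{j+1}\cong\varphi^*(\fn^{j+1}/\fn^{j+2}),
\]
where we use (\ref{eq-Fiso}). The horizontal elements of a Frobenius pullback are those of the form $x\otimes1$. Hence $a-Fx\in\fn^{j+1}$ for some $x\in\fn^{j+1}$.

Replace $s$ by $se^{-x}$. By (\ref{eq-gauge}) and (N2), the new pair is congruent to $(a+x-Fx,\ \omega-\nabla x)$ modulo $p\fn^j$. Since $p\fn^j\subset\fn^{j+1}$, it has level $j+1$.
\end{proof}

\subsection{Slopes greater than one}\label{sub-big}
We now return to the whole Lie algebra $\fu$.

\begin{lemma}\label{lem-large}
If there is a splitting over $K$ of level $n$ in slopes at most one, then there is a splitting over $K$ of level $n$.
\end{lemma}
\begin{proof}
We treat the finitely many slopes $\lambda>1$ in increasing order. Suppose that the components of $a$ and $\omega$ in $\fu_{\lambda'}$ have coefficients in $\fn^n$ for all $\lambda'<\lambda$. The bracket is graded, so the non-linear terms in the $\lambda$-component of (\ref{eq-structure}) involve only these components. By (N2),
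\begin{equation}\label{eq-lambda}
\omega_\lambda+\nabla a_\lambda-\theta\omega_\lambda\in p^c\fn^n\otimes\Omega .
\end{equation}
Replacing $s$ by $se^x$ with $x\in\fu_\lambda$ changes $a_\lambda$ to $a_\lambda-x+Fx$. It does not change the earlier components, so (\ref{eq-lambda}) remains true.

By (\ref{eq-pbasis}) and (\ref{eq-Fiso}), each $x\in\fu_\lambda$ has a unique expression $x=\sum_It^IF(x_I)$. Moreover, $x\in\fn^j$ if and only if $x_I\in\fn^{j+1}$ for all $I$. With $\nabla_i=\nabla(t_i\,\partial/\partial t_i)$, we have
\begin{equation}\label{eq-derivative}
(\nabla_ix)_I=(I_i+p\nabla_i)x_I .
\end{equation}
Define additive operators on $\fu_\lambda$ and $\fu_\lambda\otimes\Omega$ by
\[
\psi(x)=x_0,\qquad\psi_1\Big(\sum_i y_i\,d\log t_i\Big)=p^{-1}\sum_i\psi(y_i)\,d\log t_i .
\]
Then $\psi F=1$, $\psi_1\theta=1$, and $\psi_1\nabla=\nabla\psi$. The operator $\psi$ sends $V^j\fn_\lambda$ into $V^{j+1}\fn_\lambda$. By (\ref{eq-lattices}), $\psi_1$ preserves each $V^j\fn_\lambda\otimes\Omega$. Both operators are topologically nilpotent. For $\psi_1$ this holds because $p^{-1}V$ has slope $\lambda-1>0$.

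Replacing $s$ by $se^x$ with $x=-(1-\psi)^{-1}\psi(a_\lambda)$, we may assume that $\psi(a_\lambda)=0$. Applying $\psi_1$ to (\ref{eq-lambda}) then gives $(\psi_1-1)\omega_\lambda\in p^c\fn^n\otimes\Omega$. Hence $\omega_\lambda\in p^c\fn^n\otimes\Omega$. By the choice of $c$ we get $\theta\omega_\lambda\in\fn^n\otimes\Omega$, and so $\nabla a_\lambda\in\fn^n\otimes\Omega$ by (\ref{eq-lambda}).

For $I\ne0$, choose $i$ with $I_i\ne0$. The operator $I_i+p\nabla_i$ is an automorphism both of $\fu_\lambda$ and of $V^{n+1}\fn_\lambda$. So (\ref{eq-derivative}) shows that $(a_\lambda)_I\in\fn^{n+1}$. Since $(a_\lambda)_0=0$, we conclude that $a_\lambda\in\fn^n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-D}}
Any splitting over $K$ has level $j_0$ for some $j_0\le0$. Let $n\ge0$. Apply Lemma \ref{lem-small} a total of $n-j_0$ times, and then apply Lemma \ref{lem-large}. This gives a splitting $s$ of level $n$ over a purely inseparable extension $K_n$ with
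\[
[K_n:K]\le p^{h(n-j_0)}.
\]
By (N1), $s(V^nN)$ is stable under the connection of $\cE_{K_n}$. It is thus a crystalline lattice.

Now pull back along the Frobenius-equivariant embedding of the frame of $K_n$ into $W(K^{\perf})$. The product
\[
g=e^{-Va}e^{-V^2a}e^{-V^3a}\cdots
\]
converges in $\exp(\fn^n\otimes W(K^{\perf}))$, and it satisfies $g^{-1}e^aF(g)=1$. So $sg$ is $F$-equivariant, which means that $sg=s_\infty$. The element $g$ preserves $V^nN$. Over $W(K^{\perf})$ we therefore have
\[
s(V^nN)=s_\infty(V^nN)=F^{-n}s_\infty(N)=F^{-n}M .
\]
Hence $F^{-n}M$ is defined over $K_n$. \qed

\section{Specialization}\label{section-special}

We show in \S\ref{sub-jump} that the exponent of Definition \ref{def-exponent} drops at each jump of the Newton polygon. In \S\ref{sub-variation} we show that it bounds the invariant $\delta$. Theorem \ref{thm-B} is proved in \S\ref{sub-proofB}.

\subsection{Jumps of the Newton polygon}\label{sub-jump}
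Let $R$ be the local ring of a smooth $k$-variety at a point of codimension one. Denote its fraction field by $K$ and its residue field by $\kappa$. Let $\cE$ be an $F$-isocrystal over $R$.

\begin{prop}\label{prop-jump}
Let $M$ be a lattice in $\cE_K$ of exponent at most $h$. Then $M$ extends uniquely to a lattice $M_R$ in $\cE$, and its special fiber $M_\kappa$ has exponent at most $h$. If the Newton polygons of $\cE_K$ and $\cE_\kappa$ differ, then $M_\kappa$ has exponent at most $h-1$.
\end{prop}
\begin{proof}
Choose fields $K_n$ as in Definition \ref{def-exponent}. The integral closure $R_n$ of $R$ in $K_n$ is a discrete valuation ring, finite over $R$. It is again a local ring of a smooth variety, and $R_n^{\perf}=R^{\perf}$. Let $e_n$ be its ramification index and $\kappa_n$ its residue field. Then
\begin{equation}\label{eq-ef}
e_n\,[\kappa_n:\kappa]=[K_n:K]\le Cp^{hn}.
\end{equation}
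Any extension of $M$ must equal $M_R=M\cap\cE^{\perf}$. By Lemma \ref{lem-extend}, $M_R$ is a lattice, and $F^{-n}M_R$ comes from a crystalline lattice over $R_n$. Therefore $F^{-n}M_\kappa$ is defined over $\kappa_n$. This proves the first assertion.

Suppose now that the Newton polygons differ. Then for some $i$, the smallest slope of $\bigwedge^i\cE_\kappa$ is greater than the smallest slope of $\bigwedge^i\cE_K$. Over a perfect field, the smallest slope is the limit of $m^{-1}v_p(F^m)$, where $v_p(F^m)$ is the least valuation of an entry of the matrix of $F^m$ in a fixed basis \cite[\S1.4]{Kat}. Fix a sufficiently large $m$, and write the matrix of $F^m$ on $\bigwedge^iM_R$ as $p^bA$, where $A$ has entries in $W(R^{\perf})$ and $A\not\equiv0$ modulo $p$. Then the image of $A$ over $W(\kappa^{\perf})$ is divisible by $p$.

The entries of $A$ modulo $p$ thus generate a non-zero proper ideal of $R^{\perf}$. This ideal does not depend on the basis. Let $\gamma>0$ be its valuation, normalized so that a uniformizer of $R$ has valuation one.

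Apply the same construction to $F^{-n}M_R$. In the basis obtained by applying $F^{-n}$ to the previous one, the matrix $A$ is replaced by $\sigma^{-n}(A)$. So the new ideal has valuation $\gamma p^{-n}$. On the other hand, $F^{-n}M_R$ has a basis in which the matrix of $F$ has entries in $\cO_n[1/p]$, for a frame $\cO_n$ of $R_n$. So the new ideal is generated by elements of $R_n$. Hence $\gamma p^{-n}\ge1/e_n$. By (\ref{eq-ef}),
\[
[\kappa_n:\kappa]\le C\gamma\,p^{(h-1)n}.\qedhere
\]
\end{proof}

\subsection{Variation of the lattice}\label{sub-variation}

\begin{prop}\label{prop-variation}
Let $\cE$ and $K$ be as in \S\ref{sub-slope}. If a lattice $M$ in $\cE$ has exponent at most $h$, then $\delta(M)\le h$.
\end{prop}
\begin{proof}
Put $\delta=\delta(M)$. Choose a basis of $D_k$ whose span contains $P=\gr M\otimes W(\overline K)$, and use it to regard $P$ as a sublattice of $W(\overline K)^r$. In this basis, $F^{-n}=b_n\sigma^{-n}$ with $b_n\in\mathrm{GL}_r(W(k)[1/p])$.

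Let $K_n$ be as in Definition \ref{def-exponent}, with frame $\cO_n$. Passing to the graded lattice commutes with the extension $\cO_n\subset W(\overline K)$. So $F^{-n}P$ has a basis with coordinates in $\cO_n^{\sep}[1/p]$. The same then holds for $\sigma^{-n}P=b_n^{-1}F^{-n}P$. As $\sigma^{-n}P\subset W(\overline K)^r$, it is spanned by the columns of a matrix $g_n$ with entries in $\cO_n^{\sep}\subset W(K_n^{\sep})$.

The sublattices of $W^r$ with the same elementary divisors as $P$ form a Schubert cell $S$, which is the perfection of a quasi-projective $\ff_p$-scheme \cite{Zhu}, \cite{BS}. Choose an affine open subscheme $S'\subset S$ containing $P$, and functions $x_1,\dots,x_\delta$ on $S'$ whose values at $P$ are algebraically independent. All the points $\sigma^{-n}P$ lie in $S'$, and $x_i(\sigma^{-n}P)=x_i(P)^{p^{-n}}$.

Take $l$ larger than the exponents of the elementary divisors. The matrices over $W_l$ whose columns define a point of $S'$ form the perfection of a locally closed subscheme $T$ of the affine space of Witt coordinates over $\ff_p$. For some $c$, the pullbacks of the functions $x_i^{p^c}$ are regular functions on $T$ itself. Evaluating them at $g_n$ gives
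\[
x_i(P)^{p^{c-n}}\in K_n^{\sep}\qquad\text{for all }n\ge0 .
\]

After enlarging $c$, we may assume that the elements $y_i=x_i(P)^{p^c}$ lie in $K^{\sep}$. Complete them to a transcendence basis of $K^{\sep}$ over $k$. Let $L$ be the separable closure of the field generated by this basis. Then $K^{\sep}$ is finite over $L$, and
\[
[K_n:K]\cdot[K^{\sep}:L]=[K_n^{\sep}:L]\ge[L(y_1^{1/p^n},\dots,y_\delta^{1/p^n}):L]=p^{\delta n}.
\]
Letting $n\to\infty$ gives $\delta\le h$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-B}}\label{sub-proofB}
Refine the closures of the $z_i$ to a chain
\[
Y=Y_0\supset Y_1\supset\dots\supset Y_l=\overline{\{z_m\}}
\]
of irreducible closed subvarieties, each of codimension one in the preceding one. The generic Newton polygon changes at no fewer than $m$ of these steps.

Let $K^{(0)}=k(Y)$, and let $M^{(0)}$ be a geometrically constant lattice over $K^{(0)}$. In case $(ii)$ we take the generic fiber of the given lattice. By Theorem \ref{thm-D}, $M^{(0)}$ has exponent at most $h(\cE)$.

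Suppose that we have a lattice $M^{(i)}$ of finite exponent over a finite extension $K^{(i)}$ of $k(Y_i)$. Choose a point above the generic point of $Y_{i+1}$ on the normalization of $Y_i$ in $K^{(i)}$. It has codimension one, so the normalization is smooth there. Let $K^{(i+1)}$ be its residue field. Proposition \ref{prop-jump} specializes $M^{(i)}$ to a lattice $M^{(i+1)}$ over $K^{(i+1)}$.

By the same proposition, the last lattice $M^{(l)}$ has exponent at most $h(\cE)-m$. This number must be non-negative, which proves $(i)$. In case $(ii)$, the uniqueness in Proposition \ref{prop-jump} shows that each $M^{(i)}$ is the pullback of the given lattice. Proposition \ref{prop-variation} then gives $\delta(z_m)=\delta(M^{(l)})\le h(\cE)-m$. The assertion about codimensions follows from $(i)$ and Lemma \ref{lem-purity}. \qed

\section{Local systems and Shimura varieties}\label{section-app}

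In \S\ref{sub-proofA} we apply Theorem \ref{thm-B} to all the crystalline companions of a local system at once, which proves Theorem \ref{thm-A}. In \S\ref{sub-proofC} we prove Corollary \ref{cor-C}. In \S\ref{sub-examples} we test the bounds on Shimura varieties.

\subsection{Proof of Theorem \ref{thm-A}}\label{sub-proofA}
Let $\overline{\qq}$ be the algebraic closure of $\qq$ in $\overline{\qq}_\ell$. We use the following results about an irreducible lisse sheaf $\cL'$ with determinant of finite order on a smooth variety over a finite field.
\begin{enumerate}[(1)]
\item The Frobenius eigenvalues of $\cL'$ are algebraic numbers of bounded degree. They have absolute value one at every archimedean place, and they are units at every finite place not above $p$ \cite{Laf}, \cite{Del12}.
\item For each embedding $\tau:\overline{\qq}\to\overline{\qq}_p$, there is an irreducible overconvergent $F$-isocrystal $\cL'_\tau$ with coefficients in $\overline{\qq}_p$ whose Frobenius polynomials are the images under $\tau$ of those of $\cL'$. This is due to Abe \cite{Abe} for curves and to Kedlaya \cite{Ked2} in general.
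\item A semisimple overconvergent $F$-isocrystal with coefficients in $\overline{\qq}_p$ is determined by its Frobenius polynomials \cite{Abe}.
\end{enumerate}
By (2), the sheaf $\cL$ has semisimple companions $\cL_\tau$ of rank $r$. By (3), the isomorphism class of $\End(\cL_\tau)$ depends only on the restriction of $\tau$ to the adjoint trace field. Choose embeddings $\tau_1,\dots,\tau_e$ with distinct restrictions. Let $L/\qq_p$ be a finite Galois extension over which all the $\cL_{\tau_i}$ are defined. Put
\[
\cA_i=\End_L(\cL_{\tau_i}),\qquad\cE=\bigoplus_{i=1}^e\cA_i .
\]
We regard $\cE$ as an $F$-isocrystal with coefficients in $\qq_p$, and write $\cE_Y$ for its pullback to $Y$.

\begin{lemma}\label{lem-hbound}
We have $h(\cE_Y)\le e\lfloor r^2/4\rfloor$.
\end{lemma}
\begin{proof}
The object $\cE\otimes_{\qq_p}L$ is the direct sum of the Galois conjugates of the $\cA_i$. Each conjugate has the form $\End(\cL_\tau)$, and is therefore $L$-linearly isomorphic to one of the $\cA_i$.

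Let $\cO$ be a frame for $k(Y)$, let $B$ be an algebraic closure of $\cO[1/p]$, and fix an embedding $L\to B$. Let $A_i$ be the summand of $\gr\cA_i\otimes B$ on which $L$ acts through this embedding. By the previous paragraph, the faithful representation $\gr\cE_Y\otimes B$ of $U$ is a sum of copies of the $A_i$.

Each $A_i$ is a graded matrix algebra of degree $r$, on which $U$ acts by algebra automorphisms. So there is a graded embedding
\[
\fu\otimes B\subset\bigoplus_{i=1}^e\Der(A_i)\cong\bigoplus_{i=1}^e\mathfrak{pgl}_r .
\]
The grading on the $i$-th summand is given by the differences of the $r$ generic slopes of $\cL_{\tau_i}$ on $Y$. Now apply Lemma \ref{lem-schur}.
\end{proof}

Choose a maximal Newton polygon of $\cE$ on $Y$, and let $Z$ be an irreducible component of the corresponding stratum. This stratum is closed. By Lemma \ref{lem-purity}, Theorem \ref{thm-B}$(i)$, and Lemma \ref{lem-hbound}, the codimension of $Z$ in $Y$ is at most $e\lfloor r^2/4\rfloor$.

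Let $C\to Z$ be a map from a smooth proper curve, and descend it to a finite field. The Newton polygon of $\cE$ is constant on $C$. So $\cE_C$ has a slope filtration by convergent sub-$F$-isocrystals \cite[\S4]{Ked1}. These are overconvergent, because $C$ is proper. Hence, for every $\tau$, the irreducible constituents of $\End(\cL_\tau)_C$ are isoclinic.

Let $\cL'$ be an irreducible constituent of $\End(\cL)_C$. By class field theory, a twist $\cL''$ of $\cL'$ by a constant algebraic character has determinant of finite order. By (2) and (3), each companion $\cL''_\tau$ is a constant twist of an irreducible constituent of $\End(\cL_\tau)_C$. It is therefore isoclinic. Its slope is zero, since its determinant has finite order. Together with (1), this shows that the Frobenius eigenvalues of $\cL''$ are roots of unity of bounded order. By Chebotarev's theorem, the traces of the monodromy group of $\cL''$ take only finitely many values. As $\cL''$ is irreducible, this group is finite by Burnside's theorem.

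The sheaf $\End(\cL)_C$ is pure, so it is geometrically semisimple \cite[3.4.1]{Del80}. Its geometric monodromy is therefore finite. Since $\det\cL$ has finite order, the same is true for $\cL_C$. This proves the first assertion of Theorem \ref{thm-A}. If $\cL$ is large, then $Z$ is a point, and the second assertion follows by taking $Y=X_k$. \qed

\subsection{Proof of Corollary \ref{cor-C}}\label{sub-proofC}
Let $\cE$ be the value of the $G$-isocrystal on the chosen faithful representation. A proper generization of $z$ is not basic, so its Newton point is strictly larger than that of $z$ \cite{RR}. Its image under the faithful representation then has strictly larger Euclidean norm. So the Newton polygon of $\cE$ at $z$ differs from its Newton polygon at every proper generization.

By Lemma \ref{lem-purity}, there is a chain as in Theorem \ref{thm-B} of length $m=\dim Y-\dim Z$ ending at $z$. Using $(a)$, $(b)$, Theorem \ref{thm-B}$(ii)$, and (\ref{eq-hG}), we find
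\[
\sum_{\langle\alpha,\nu\rangle>0}\langle\alpha,\nu\rangle=\dim Y=m+\delta(z)\le h(\cE)\le\sum_{0<\langle\alpha,\nu\rangle\le1}\langle\alpha,\nu\rangle .
\]
Hence no root satisfies $\langle\alpha,\nu\rangle>1$. \qed

\subsection{Sharpness}\label{sub-examples}

\begin{ex}
Let $Y$ be a component of the special fiber of a Shimura variety of Hodge type at an odd prime of hyperspecial level, with the lattice given by its Dieudonn\'e crystal. The generic point is $\mu$-ordinary, and $h_G(\bar\mu)=\langle2\rho,\mu\rangle=\dim Y$. The basic locus is uniformized by the Rapoport--Zink space \cite{HP}. So $\delta(z)=\dim\overline{\{z\}}$ at each of its generic points $z$. For a chain ending at $z$ as in Lemma \ref{lem-purity}, the inequality of Theorem \ref{thm-B}$(ii)$ is an equality.
\end{ex}

\begin{ex}
Take a compact unitary Shimura variety of PEL type, attached to a division algebra of degree $r\ge2$ over a CM field whose maximal totally real subfield $E^+$ has degree $e$. Assume that the signature is $(a,r-a)$ at every real place, where $0<a<r$. Let $X$ be a geometrically connected component of its reduction at a good prime which splits completely in the CM field. Then $\dim X=ea(r-a)$. The Tate module of the universal abelian scheme gives an irreducible sheaf $\cL$ of rank $r$, which we twist to have determinant of finite order. Its adjoint trace field is contained in $E^+$.

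Let $Z$ be an irreducible closed subvariety such that $\cL$ has finite monodromy on all curves in $Z$. By the Lefschetz theorem, the monodromy is finite on the smooth locus of $Z$. Hence the geometric generic fiber of the abelian scheme over $Z$ is isogenous to a constant abelian variety \cite{Oor74}. So $\dim Z$ is at most the dimension of an affine Deligne--Lusztig variety, which is at most $\langle\rho,\mu\rangle=\frac12\dim X$ \cite{Zhu}. For $a=\lfloor r/2\rfloor$, the codimension of $Z$ is therefore at least $\frac e2\lfloor r^2/4\rfloor$. This shows that the first bound in Theorem \ref{thm-A} is optimal up to a factor of two.

For $a=1$, all the affine Deligne--Lusztig varieties that occur have dimension zero. So $\cL$ is large, and $\dim X=e(r-1)$. For $r=2$ and $r=3$ this equals $e\lfloor r^2/4\rfloor$.
\end{ex}

\end{document}
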